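\documentclass[a4paper,reqno,oneside]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\title[Transference of Dirac-type theorems to random hypergraphs]{Transference of Dirac-type theorems\\ to random hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
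\newcommand{\cZ}{\mathcal Z}
\newcommand{\Hrnp}{H^{(r)}(n,p)}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ex}{ex}

\begin{document}

\begin{abstract}
A Dirac-type theorem states that a minimum degree condition forces a given spanning subgraph $H$. We prove that every such theorem about vertex degrees, for every $r$-uniform hypergraph $H$ of bounded degree, holds in almost spanning form in the binomial random hypergraph $\Hrnp$ once $p\ge n^{-1/m_r(H)}\ln^{26}n$, where $m_r(H)$ is the $r$-density of $H$. This follows from a container theorem for $H$-free hypergraphs in which the order of $H$ is unrestricted. For Hamilton $\ell$-cycles we prove a spanning Dirac-type theorem under minimum $d$-degree conditions, for all $1\le\ell\le d<r$ and $p\ge \ln^{22r}n/n^{r-\ell}$. Both bounds on $p$ are optimal up to polylogarithmic factors, and the condition $\ell\le d$ cannot be dropped.
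\end{abstract}
\maketitle

\section{Introduction}

Dirac~\cite{Dirac} proved that minimum degree $n/2$ forces a Hamilton cycle in a graph on $n\ge3$ vertices, and analogous conditions are now known for many spanning graphs and hypergraphs. Under the name of \emph{local resilience}, Sudakov and Vu~\cite{SudVu} asked which of these theorems survive when the complete graph is replaced by a sparse random one. The model answer is due to Lee and Sudakov~\cite{LeeSud}: if $p\gg\ln n/n$, then asymptotically almost surely (a.a.s.) every subgraph of $G(n,p)$ with minimum degree at least $(1/2+\gamma)pn$ is Hamiltonian. Further results concern almost spanning trees~\cite{BCS} and, for $p\ge C(\ln n/n)^{1/\Delta}$, wide classes of graphs of maximum degree $\Delta$~\cite{ABET,ABHKP,ABKN}.

In random hypergraphs, progress has been made one structure at a time. Write $\Hrnp$ for the $r$-uniform hypergraph (or \emph{$r$-graph}) on $[n]$ which contains each $r$-set independently with probability $p$. Clemens, Ehrenm\"uller and Person~\cite{CEP} proved a Dirac-type theorem for Hamilton Berge cycles in $\Hrnp$ within a polylogarithmic factor of the optimal probability. Later results treat perfect matchings for $p\ge\max\{n^{-r/2+o(1)},Cn^{2-r}\}$ (Ferber and Kwan~\cite{FK}), tight Hamilton cycles under a codegree condition for $p\ge n^{-1+o(1)}$ (Allen, Parczyk and Pfenninger~\cite{APP}), and loose Hamilton cycles for $p\ge n^{-(r-1)/2+o(1)}$ (Alvarado, Kohayakawa, Lang, Mota and Stagni~\cite{AKLMS}).

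For a \emph{fixed} $r$-graph $H$, on the other hand, there is a general principle. By the work of Conlon and Gowers~\cite{CG}, Schacht~\cite{Schacht} and Friedgut, R\"odl and Schacht~\cite{FRS}, Tur\'an-type and Ramsey-type theorems for $H$ transfer to $\Hrnp$ when $p\gg n^{-1/m_r(H)}$, with the exponent defined as follows.

\begin{definition}
The \emph{$r$-density} $m_r(H)$ is the maximum of $\frac1{r-1}$ and of the ratios $\frac{e(J)-1}{v(J)-r}$ over all $J\subseteq H$ with at least two edges. (The term $\frac1{r-1}$ matters only if $H$ is a matching.)
\end{definition}

The container method~\cite{BMS,ST} explains this principle: all $H$-free $r$-graphs lie in few containers, each of which is close to being $H$-free. Very recently, containers have been made to work for \emph{graphs} $H$ of bounded degree and linear order. The preprints~\cite{CPP,SRC,URC} obtain Ramsey and universality theorems in this way; for instance, by~\cite{CPP}, $G(n,p)$ is a.a.s.\ Ramsey for such an $H$ on at most $cn$ vertices if $p\ge Cn^{-1/m_2(H)}\ln^2n$. Our aim is to establish the principle in every uniformity and up to almost spanning $H$, which is the range that Dirac-type theorems require.

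We identify an $r$-graph $G$ with its edge set. The degree $\deg_G(Z)$ of a vertex set $Z$ is the number of edges containing it, $\delta_d(G)$ is the minimum degree of a $d$-set, and $\Delta_1(G)$ is the maximum vertex degree.

\subsection*{Main results}
The first theorem uses the dense result as a black box, so the dense threshold need not be known.

\begin{theorem}\label{thm:main}
For all integers $r\ge2$, $\Delta\ge1$, every real $\gamma>0$ and every $p=p(n)$, the following holds a.a.s.\ for $\Gamma=\Hrnp$. Let $H$ be an $r$-graph on $h$ vertices with $\gamma n\le h\le(1-\gamma)n$ and
\begin{equation}\label{eq:H}
\Delta_1(H)\le\Delta,\qquad p\ge n^{-1/m_r(H)}\ln^{26}n .
\end{equation}
If every $r$-graph on $h$ vertices with minimum vertex degree at least $\alpha\binom h{r-1}$ contains $H$, then so does every spanning subgraph $G\subseteq\Gamma$ with $\delta_1(G)\ge(\alpha+\gamma)p\binom n{r-1}$.
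\end{theorem}

Nothing else is assumed about $H$: it need not be linear, and it may be an expander. As an example, the theorem of Reiher, R\"odl, Ruci\'nski, Schacht and Szemer\'edi~\cite{RRRSS} now implies that for $p\ge\ln^{27}n/n$, a.a.s.\ every $G\subseteq H^{(3)}(n,p)$ with $\delta_1(G)\ge(\frac59+\gamma)p\binom n2$ has tight cycles of all lengths between $\gamma n$ and $(1-\gamma)n$.

Theorem~\ref{thm:main} is a consequence of a deterministic statement.

\begin{theorem}\label{thm:containers}
For all integers $r\ge2$, $\Delta\ge1$ and every real $\gamma>0$ there are $K,c>0$ such that the following holds for large $n$. For every non-empty $r$-graph $H$ on at most $n$ vertices with $\Delta_1(H)\le\Delta$ there is a family $\cC$ of at most $\exp\big(Kn^{r-1/m_r(H)}\ln^{25}n\big)$ $r$-graphs on $[n]$ such that
\begin{enumerate}[(i)]
\item every $H$-free $r$-graph on $[n]$ is contained in some $C\in\cC$, and
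\item every $C\in\cC$ has an $H$-free spanning subgraph $D$ with $|C\setminus D|\le\gamma n^r$. If $v(H)\le cn$, then there is not even a homomorphism from $H$ to $D$.
\end{enumerate}
\end{theorem}

It transfers other extremal results equally well. Below, $\ex(n,H)$ is the maximum size of an $H$-free $r$-graph on $n$ vertices.

\begin{corollary}\label{cor:transfer}
For all integers $r>d\ge1$, $\Delta,s\ge1$ and every real $\gamma>0$ there is $c>0$ such that a.a.s.\ $\Gamma=\Hrnp$ has the following properties for all $H$ as in Theorem~\ref{thm:containers} that satisfy~\eqref{eq:H}.
\begin{enumerate}[(a)]
\item Suppose that $H$ is contained in every $r$-graph on $[n]$ in which all but at most $\gamma n^d$ of the $d$-sets have degree at least $\alpha\binom n{r-d}$. Then $H$ is contained in every spanning $G\subseteq\Gamma$ with $\delta_d(G)\ge(\alpha+\gamma)p\binom n{r-d}$.
\item Every $H$-free subgraph of $\Gamma$ has at most $p\,(\ex(n,H)+\gamma n^r)$ edges.
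\item If $v(H)\le cn$, then every $s$-colouring of the edges of $\Gamma$ has a monochromatic copy of $H$.
\end{enumerate}
\end{corollary}

For Hamilton cycles we can cover all vertices. An \emph{$\ell$-path} (\emph{$\ell$-cycle}) is an $r$-graph whose vertices are ordered linearly (cyclically) and covered by the edges, so that each edge consists of $r$ consecutive vertices and consecutive edges share exactly $\ell$ vertices. The cases $\ell=1$ and $\ell=r-1$ are the loose and the tight one. The \emph{ends} of an $\ell$-path are the ordered tuples of its first $\ell$ and its last $\ell$ vertices. Let $\mu_d(r,\ell)$ be the infimum of all $\alpha$ such that, for large $m\equiv\ell\pmod{r-\ell}$, every $r$-graph on $m$ vertices with minimum $d$-degree at least $\alpha\binom m{r-d}$ has a spanning $\ell$-path with any two prescribed disjoint ends. Kelly, M\"uyesser and Pokrovskiy~\cite{KMP} use such a Hamilton connectedness threshold for a similar purpose.

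\begin{theorem}\label{thm:Hamilton}
Let $r\ge3$, $1\le\ell\le d<r$ and $\gamma>0$. If $r-\ell$ divides $n$ and $p\ge\ln^{22r}n/n^{r-\ell}$, then a.a.s.\ every spanning subgraph $G\subseteq\Hrnp$ with $\delta_d(G)\ge(\mu_d(r,\ell)+\gamma)p\binom n{r-d}$ contains a Hamilton $\ell$-cycle.
\end{theorem}

For $d>\ell$ this covers every $p$ for which $\Hrnp$ typically has positive minimum $d$-degree, and for $d=\ell$ it misses only a polylogarithmic factor. Intersecting $\Hrnp$ with a dense extremal example shows that the constant cannot be smaller than the Dirac threshold for Hamilton $\ell$-cycles. We do not prove that $\mu_d(r,\ell)$ always equals this threshold. It does for $d=r-1$, where the absorbing proofs in~\cite{KMO,RRS} give $\frac12$ if $r-\ell$ divides $r$ and $1/\big(\lceil\frac r{r-\ell}\rceil(r-\ell)\big)$ otherwise; see~\cite{KMP}.

The condition $\ell\le d$ is needed, and for the same reason Theorem~\ref{thm:main} fails for $h=n$. Indeed, let $d<\ell$ and $n^{\ell-r}\le p=o(n^{\ell-r+1})$. Fix a vertex $v$, mark each $\ell$-set $S\not\ni v$ for which $S\cup\{v\}$ lies in an edge, and delete all edges that avoid $v$ and contain a marked set. A.a.s.\ each $(\ell-1)$-set lies in $o(n)$ marked sets, and so each $d$-set loses only $o(pn^{r-d})$ edges. But no Hamilton $\ell$-cycle remains, since two consecutive edges of which just one contains $v$ meet in a marked set.

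The exponent in~\eqref{eq:H} is also best possible. If $J\subseteq H$ attains $m_r(H)$ and $n^{1-r}\ln n\ll p\ll n^{-1/m_r(H)}$, then a.a.s.\ only $o(pn^r)$ edges of $\Gamma$ lie in copies of $J$, and deleting them destroys $H$. Sparing the edges at a suitable set of $o(n)$ vertices keeps all degrees almost intact, and still destroys $H$ if it contains $\Omega(n)$ disjoint copies of $J$.

The proofs use the container theorem of Campos and Samotij~\cite{CS} and a large deviation form of the theorem of Park and Pham~\cite{PP} (Proposition~\ref{prop:deviation}). Bounds of this kind were proposed in~\cite{CS}, and the combination of the two methods is the subject of~\cite{CPP}. We claim no priority for that step, and prove the version we need in order to be self-contained. The main new ingredient is Lemma~\ref{lem:embedding}, an almost spanning relative of Keevash's hypergraph blow-up lemma~\cite{Keevash} which avoids a family of forbidden subgraphs of arbitrary sizes. We have not optimised the powers of $\ln n$.

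\subsection*{Organization of the paper}
Sections~\ref{sec:tools} and~\ref{sec:definitions} collect probabilistic tools and facts about covers and hypergraph regularity. Section~\ref{sec:containers} provides a container lemma and Section~\ref{sec:embedding} the embedding lemma. In Section~\ref{sec:main} we prove Theorem~\ref{thm:containers}, Corollary~\ref{cor:transfer} and Theorem~\ref{thm:main}, and in Section~\ref{sec:Hamilton} we prove Theorem~\ref{thm:Hamilton}.

\section{Probabilistic tools: concentration and the local lemma}\label{sec:tools}

We write $V_p$ for the binomial random subset of a finite set $V$, and $\|\cdot\|$ for the Euclidean norm or the corresponding operator norm. We use McDiarmid's bounded differences inequality, and Chernoff's inequality in the following form (see~\cite{JLR}): if $X$ is a sum of independent $[0,1]$-valued variables, then $\PP[|X-\EE X|\ge t]\le2\exp\big(-t^2/(2\EE X+2t/3)\big)$. The next statement follows from~\cite[Theorem~4.1.1]{Talagrand} and Jensen's inequality.

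\begin{theorem}[Talagrand's inequality]\label{thm:Talagrand}
If $P\subseteq\mathbb R^V$ is convex and non-empty, then
\[
\PP[\one_{V_p}\in P]\le\exp\big(-\tfrac14\,\EE\operatorname{dist}(\one_{V_p},P)^2\big).
\]
\end{theorem}

\begin{theorem}[Matrix Bernstein inequality~\cite{Tropp}]\label{thm:Bernstein}
Let $Z_i$ be independent $d_1\times d_2$ matrices with $\EE Z_i=0$ and $\|Z_i\|\le R$, and suppose that $\sum\EE Z_iZ_i^T$ and $\sum\EE Z_i^TZ_i$ have norm at most $v$. Then
$\PP\big[\|\sum Z_i\|\ge t\big]\le(d_1+d_2)\exp\big(-t^2/(2v+2Rt/3)\big)$.
\end{theorem}

\begin{lemma}[Local lemma]\label{lem:local}
Consider finitely many events in one of the following settings.
\begin{enumerate}[(a)]
\item The probability space is a product, and each event $E$ is determined by a non-empty set $\supp E$ of coordinates.
\item Each event $E$ says that a uniformly random bijection between two disjoint sets extends a given non-empty partial bijection, and $\supp E$ is the union of the domain and the range of the latter.
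\end{enumerate}
Let $0<\theta<1$, and call $\sum_{E\colon y\in\supp E}(1-\theta)^{-|\supp E|}\PP[E]$ the \emph{load} of $y$. If all loads are at most $\theta$, then with positive probability none of the events occurs.
\end{lemma}
\begin{proof}
Joining events with intersecting supports gives a negative dependency graph; for (b) see Lu and Sz\'ekely~\cite{LuSz}. Put $x_E=(1-\theta)^{-|\supp E|}\PP[E]$. The product of $1-x_{E'}$ over the neighbours $E'$ of $E$ is at least $(1-\theta)^{|\supp E|}$, so the lopsided Lov\'asz local lemma applies.
\end{proof}

\section{More definitions and auxiliary lemmas}\label{sec:definitions}

\subsection{Covers}
Let $\cF$ be a family of non-empty subsets of $V$. A set is \emph{$\cF$-free} if it contains no member of $\cF$, and $\cF[C]$ denotes the family of members contained in $C$.

\begin{definition}[Cover weight]
A family $\cG$ of non-empty sets \emph{covers} $\cF$ if every member of $\cF$ contains a member of $\cG$. For $q>0$ we put $w_q(\cG)=\sum_{T\in\cG}q^{|T|}$, and we let $c_q(\cF)$ be the minimum of $w_q(\cG)$ over all covers $\cG$ of $\cF$.
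\end{definition}

\subsection{Quasirandom colourings}
Fix $r$ and a set $V$ of $n$ vertices. A \emph{$k$-colouring} is a map $\xi$ from the non-empty subsets of $V$ of size at most $r$ to $[k]$. Two $r$-sets lie in the same \emph{cell} if some bijection between them preserves the colours of all subsets. For $x\in V^j$ let $\one_i(x)=1$ if the entries of $x$ form a $j$-set of colour $i$, and $\one_i(x)=0$ otherwise.

\begin{definition}[$\eps$-quasirandomness]
A $k$-colouring is \emph{$\eps$-quasirandom} if
\[
\Big|\EE_{x\in V^j}\big(\one_i(x)-\tfrac1k\big)f_1(x)\cdots f_j(x)\Big|\le\eps
\]
for all $i\in[k]$, $j\in[r]$ and $f_1,\dots,f_j\colon V^j\to[0,1]$ such that $f_a$ does not depend on $x_a$.
\end{definition}

In particular, the set $V_i$ of vertices of colour $i$ has size $(1/k\pm\eps)n$. We use the hypergraph regularity lemma in the form given by Elek and Szegedy~\cite{ES}, which is a version of the regular approximation lemma of R\"odl and Schacht~\cite{RS}.

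\begin{theorem}[Regularity lemma]\label{thm:regularity}
For all $r\ge2$, $\nu>0$ and $\eps\colon\mathbb N\to(0,1)$ there is $k_0$ such that the following holds for large $n$. For every $r$-graph $C$ on $V$ there are $k\le k_0$ and an $\eps(k)$-quasirandom $k$-colouring such that $|C\triangle C^*|\le\nu n^r$ for some union $C^*$ of cells.
\end{theorem}

In~\cite{ES}, quasirandomness is expressed as follows, for any prescribed error $\eps'(k)$. The densities of the colours in $\binom Vj$ differ by at most $\eps'(k)$, and they change by at most $\eps'(k)$ on passing to a cylinder intersection of density at least $\eps'(k)$. (A cylinder intersection consists of the $j$-sets whose $(j-1)$-subsets lie, in some order, in given $(j-1)$-graphs $B_1,\dots,B_j$.) This implies our formulation with error $2r^r\eps'(k)+O(1/n)$. Indeed, by multilinearity we may take the $f_a$ to be $\{0,1\}$-valued. For each partition $V=U_1\cup\dots\cup U_j$, the tuples in $U_1\times\dots\times U_j$ on which all $f_a$ equal $1$ form a cylinder intersection, and it remains to average over a random partition.

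\begin{lemma}[Counting lemma]\label{lem:counting}
Let $\xi$ be an $\eps$-quasirandom $k$-colouring. Let $\cS$ be a family of subsets of a finite set $K$, each of size between $2$ and $r$ and each with a colour $i_S$. Let $f$ be a product of functions $V^K\to[0,1]$, none of which depends on all coordinates of a member of $\cS$. Then
\[
\EE_{x\in V^K}\Big[f(x)\prod_{S\in\cS}\one_{i_S}(x_S)\Big]=k^{-|\cS|}\,\EE f\pm|\cS|\eps .
\]
\end{lemma}
\begin{proof}
Take a largest $S\in\cS$ and fix the coordinates outside $S$. Every other factor ignores some coordinate of $S$, so replacing $\one_{i_S}(x_S)$ by $1/k$ causes an error of at most $\eps$. Now use induction.
\end{proof}

\subsection{Matchings}
Besides Hall's theorem we need its extension by Haxell~\cite{Haxell}.

\begin{theorem}\label{thm:Haxell}
Let $\cP_1,\dots,\cP_h$ be families of $b$-sets. Suppose that for every non-empty $I\subseteq[h]$ and every set $U$ with $|U|\le(2b-1)(|I|-1)$, some member of $\bigcup_{i\in I}\cP_i$ is disjoint from $U$. Then there are pairwise disjoint sets $P_i\in\cP_i$, $i\in[h]$.
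\end{theorem}

\section{Containers}\label{sec:containers}

In this section $V$ is a set of at most $N$ elements, where $N\ge10$, and all given families consist of non-empty subsets of $V$. We put $\lambda=2\ln N$ and $\Lambda=2^{11}\lambda^{10}$, and note that $\lambda\ge\log_2N+1$.

\subsection{Nearly contained sets}
We say that $W$ \emph{nearly contains} $T$ if $|T\setminus W|<|T|/\lambda$. The advantage of this relaxation is that it can be handled by convexity.

\begin{lemma}\label{lem:near}
If $0<2\Lambda q\le p\le1$, then the probability that $V_p$ nearly contains no member of a family $\cL$ is at most $\exp\big(-p\,c_q(\cL)/(12\Lambda q)\big)$.
\end{lemma}
\begin{proof}
The event in question says that $\one_{V_p}$ lies in the closed convex set
\[
P=\Big\{y\in\mathbb R^V\colon\sum_{x\in T}y_x\le(1-1/\lambda)|T|\text{ for all }T\in\cL\Big\}.
\]
For $W\subseteq V$ let $y^W$ be the point of $P$ closest to $\one_W$, and put $a^W=\one_W-y^W$ and $J(W)=\|a^W\|^2$. By Theorem~\ref{thm:Talagrand} it suffices to show that $c_q(\cL)\le3(\Lambda q/p)\,\EE J(V_p)$.

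As $P$ is closed under decreasing coordinates, $a^W\ge0$. From $\langle a^W,y^Z-y^W\rangle\le0$ we get, for all $W$ and $Z$,
\begin{equation}\label{eq:convex}
J(Z)\ge J(W)+2\langle a^W,\one_Z-\one_W\rangle+\|a^Z-a^W\|^2 .
\end{equation}
Adding the same inequality with $W$ and $Z$ exchanged and using Cauchy--Schwarz gives
\begin{equation}\label{eq:stable}
\|a^Z-a^W\|^2\le|Z\triangle W| .
\end{equation}
Let $\theta(i)=(1+\ln i/\lambda)/(16\lambda^2)$, which lies between $1/(16\lambda^2)$ and $1/(8\lambda^2)$ for $i\in[N]$. A non-empty set $S\subseteq V\setminus W$ is a \emph{$W$-core} if $a_x^{W\cup S}\ge\theta(|S|)$ for all $x\in S$. Let $\cG(W)$ consist of the inclusion-minimal $W$-cores and of the singletons $\{x\}$ with $a^W_x\ge1/(2\lambda)$.

\step{The family $\cG(W)$ covers $\cL$.}
Suppose that $T\in\cL$ contains none of these singletons. Since $\sum_{x\in T}a_x^{W\cup T}\ge|T|/\lambda$, we have $\|a^{W\cup T}-a^W\|^2\ge|T|/(4\lambda^2)$. So $S=T\setminus W$ is non-empty and, by~\eqref{eq:convex}, satisfies $J(W\cup S)-J(W)\ge|S|/(4\lambda^2)$. Pass to a minimal non-empty $S\subseteq T\setminus W$ with this property and put $Z=W\cup S$. For $x\in S$, minimality and~\eqref{eq:convex} give $1/(4\lambda^2)\le J(Z)-J(Z\setminus\{x\})\le2a^Z_x$. Hence $S$ is a $W$-core, and it contains a minimal one.

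\step{Counting cores.}
We claim that every set $Z$ has at most $J(Z)\Lambda^m$ subsets $S$ of size $m$ that are minimal $(Z\setminus S)$-cores. To describe such an $S$, first name a set $D$ of $\lceil m/\lambda\rceil$ of its elements. The first one satisfies $a^Z_x\ge1/(16\lambda^2)$, so there are at most $2^8\lambda^4J(Z)N^{m/\lambda}\le2^8\lambda^4J(Z)e^m$ choices.

Let $\eps=1/(16\lambda^4)$ and fix an order on $V$. While $|D|<m$, take the first $x\in Z\setminus D$ that has not been queried and satisfies $a_x^Z-a_x^{Z\setminus D}\ge\eps$, query whether $x\in S$, and if so add $x$ to $D$. Such an $x$ exists. Indeed, $S\setminus D$ is not a $(Z\setminus S)$-core, so one of its elements has $a_x^{Z\setminus D}<\theta(m-|D|)\le\theta(m)-\eps\le a^Z_x-\eps$, and no element of $S\setminus D$ has been queried. The procedure therefore ends with $D=S$.

We bound the number $Q$ of queries by the dyadic argument of Rademacher and Menshov. Let $Z_j$ be $Z$ without the first $j$ elements put into $D$. Each queried $x$ has $a_x^{Z_0}-a_x^{Z_j}\ge\eps$ for some $j$, and $[0,j]$ splits into at most $\lambda$ dyadic intervals. Hence $\eps^2\le\lambda\sum(a_x^{Z_u}-a_x^{Z_v})^2$, where the sum is over all dyadic intervals $[u,v]\subseteq[0,m]$ with integer endpoints. These have total length at most $\lambda m$. Summing over $x$ and using~\eqref{eq:stable} yields $Q\le\lambda^2m/\eps^2=2^8\lambda^{10}m$. Exactly $m'=m-\lceil m/\lambda\rceil\le m-1$ answers are positive, so there are at most $(2^8\lambda^{10}m)^{m'}/m'!\le(2^8\lambda^{10})^{m-1}e^m$ sequences of answers. The initial set $D$ and the answers determine $S$, which proves the claim.

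\step{The weight of $\cG(V_p)$.}
There are at most $4\lambda^2J(W)$ singletons of the second kind in $\cG(W)$. Moreover, $\PP[V_p=W]\le p^{-|S|}\PP[V_p=W\cup S]$ for every $W$-core $S$. Therefore
\[
c_q(\cL)\le\EE w_q(\cG(V_p))\le\Big(4\lambda^2q+\sum_{m\ge1}(\Lambda q/p)^m\Big)\EE J(V_p)\le\frac{3\Lambda q}p\,\EE J(V_p).\qedhere
\]
\end{proof}

\subsection{A container lemma}
The minimal fragments of Park and Pham~\cite{PP} turn near containment into containment.

\begin{proposition}\label{prop:deviation}
There is an absolute constant $K_0$ such that, for every family $\cF$ and $0<K_0q\ln^{12}N\le p\le1$, the set $V_p$ is $\cF$-free with probability at most $2\exp(-c_q(\cF))$.
\end{proposition}
\begin{proof}
Let $R=\lfloor\log_2N\rfloor+1$ and $\sigma=10^{-6}$. Split $V_p$ into $W_0,W_1,\dots,W_R$ by placing its elements independently, with probabilities proportional to $\sigma,1,\dots,1$. Put $\cF_0=\cF$. For $i\in[R]$ consider the inclusion-minimal members of $\{F\setminus W_i\colon F\in\cF_{i-1}\}$. Those of size larger than $N/2^i$ form $\cL_i$, and the others form $\cF_i$. If $V_p$ is $\cF$-free, then the empty set never arises, so $\cF_R=\emptyset$ and $\cL_1\cup\dots\cup\cL_R$ covers $\cF$. In this case $c_q(\cL_i)\ge c_q(\cF)/R$ for some $i$.

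We claim that, given $V_p$, with probability at least $1/2$ the set $W_0$ nearly contains no member of any $\cL_i$. Fix $i$, put $h=N/2^{i-1}\ge1$, and condition also on $W_1,\dots,W_{i-1}$ and on $W_0\cup W_i$. For each outcome $W$ of $W_i$ for which $W_0$ nearly contains some $T\in\cL_i$, choose such a $T$ and put $M=T\setminus W_0$ and $Z=W\cup(T\cap W_0)$. Then $|M|<h/\lambda$ and $|Z\setminus W|\ge h/4$, so $\PP[W_i=W]\le\sigma^{h/4}\PP[W_i=Z]$. The set $Z\cup M=W\cup T$ contains a member of $\cF_{i-1}$, and by the minimality of $T$ every such member contains $T$. Hence at most $2^h$ outcomes $W$ give the same pair $(Z,M)$. There are at most $(N+1)^{h/\lambda}\le e^h$ sets $M$, so these outcomes have total probability at most $(2e\sigma^{1/4})^h\le5^{-h}$. Summing over $i$ proves the claim.

Now let $i$ be the first index with $c_q(\cL_i)\ge c_q(\cF)/R$, if there is one. This event and $\cL_i$ are determined by $W_1,\dots,W_i$, and the members of $\cL_i$ avoid these sets. Given them, $W_0$ contains every other element independently with the same probability, which is at least $\sigma p/(2\lambda)$. If $K_0$ is large, then by Lemma~\ref{lem:near} the probability that $W_0$ nearly contains no member of $\cL_i$ is at most $\exp(-c_q(\cF))$. By the claim, this is at least half the probability that $V_p$ is $\cF$-free.
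\end{proof}

\begin{theorem}[Campos and Samotij~\cite{CS}]\label{thm:CS}
For every family $\cF$ and $0<p\le\delta<1$ there are a collection of sets $S\subseteq V$ of size at most $p|V|/\delta$ and sets $C(S)\subseteq V$ with the following properties. Every $\cF$-free set lies in some $C(S)$, and $S\cup C(S)_p$ is $\cF$-free with probability at least $(1-p)^{\delta|C(S)\setminus S|}$.
\end{theorem}

\begin{lemma}[Container lemma]\label{lem:containers}
Let $p=K_0q\ln^{12}N$ and $\max\{2,4p^2N\}\le t\le pN$. For every family $\cF$ there are at most $(N+1)^{4p^2N^2/t}$ sets $C\subseteq V$, each with $c_q(\cF[C])\le t$, such that every $\cF$-free set lies in one of them.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:CS} with $\delta=t/(4pN)\le1/4$. Each $C_p$ is $\cF$-free with probability at least $e^{-2p\delta N}=e^{-t/2}$, so Proposition~\ref{prop:deviation} gives $c_q(\cF[C])\le t/2+\ln2\le t$.
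\end{proof}

\section{Embedding lemma}\label{sec:embedding}

Given an $r$-graph $C$ and a colouring, we call a cell \emph{$\eta$-full} if all but at most an $\eta$-proportion of its $r$-sets are edges of $C$. The next lemma says that one homomorphic image of $H$ in full cells produces so many copies of $H$ that they have no light cover. It is essential that $\eta$ does not depend on $k$.

\begin{lemma}[Embedding lemma]\label{lem:embedding}
For all $r\ge2$, $\Delta\ge1$ and $\gamma\in(0,1)$ there is $\eta\in(0,1)$ such that for every $k$ there are $\eps,A>0$ for which the following holds if $n$ is large. Let $C$ be an $r$-graph on an $n$-set $V$ and let $\xi$ be an $\eps$-quasirandom $k$-colouring. Let $H$ be a non-empty $r$-graph without isolated vertices and with $\Delta_1(H)\le\Delta$, and let $\psi$ be a homomorphism from $H$ to $C$ such that
\begin{enumerate}[(i)]
\item $\psi(e)$ lies in an $\eta$-full cell for every edge $e$ of $H$, and
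\item $|\psi^{-1}(V_i)|\le(1-\gamma)|V_i|$ for every $i\in[k]$.
\end{enumerate}
Then the family $\cF$ of copies of $H$ in $C$ satisfies $c_{Aq}(\cF)>qn^r$, where $q=n^{-1/m_r(H)}$.
\end{lemma}

\begin{proof}
Let $\cG$ be a family of non-empty $r$-graphs on $V$ with $w_{Aq}(\cG)\le qn^r$. We have to find a copy of $H$ in $C$ that contains no member of $\cG$.

\step{Setup.}
Put $\chi=r\Delta$, $\kappa=\chi^\chi$, $b=2^r\Delta$ and $\gamma'=\gamma/(4\chi)$. Choose an integer $s\ge2\kappa^2+2$ and then $\eta$ so that
\begin{equation}\label{eq:constants}
e^{\kappa^2+1}\kappa^2(2s)^\kappa(1-\gamma')^{s/2-\kappa^2-1}\le\frac1{12\kappa^3},\qquad
\kappa\Delta(2s)^\kappa\cdot\frac{2^{\kappa+1}\eta}{\gamma'^r}\le\frac16 .
\end{equation}
Given $k$, put $M=2k^{b+1}/\gamma'$ and $A=6\big(2\kappa\chi(2s)^\kappa M\big)^r$. In this proof, $o(1)$ denotes a quantity that can be made arbitrarily small, in terms of all these constants, by taking $\eps$ small and $n$ large.

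Two vertices of $H$ are \emph{neighbours} if they share an edge. Assign to each vertex a \emph{round} in $[\chi]$ so that neighbours get different rounds. The \emph{cone} $K(x)$ consists of $x$ and all vertices reachable from $x$ by repeatedly passing to an earlier neighbour. Each cone has at most $\kappa$ vertices, and each vertex lies in at most $\kappa$ cones. A \emph{face} is a subset of an edge of $H$ of size at least two. Let $b(x)\le b$ be the number of faces whose latest vertex is $x$.

Let $X_{i,c}$ be the set of vertices of round $c$ in $\psi^{-1}(V_i)$. By (ii) we can split $V_i$ into \emph{slices} $V_{i,c}$, $c\in[\chi]$, with $|V_{i,c}|\ge|X_{i,c}|+\gamma|V_i|/(2\chi)$. Then
\begin{equation}\label{eq:slices}
|X_{i,c}|\le(1-\gamma')|V_{i,c}|\qquad\text{and}\qquad|V_{i,c}|\ge\gamma'n/k .
\end{equation}
Write $V(x)=V_{i,c}$ for $x\in X_{i,c}$. All maps $\varphi$ below send each $x$ into $V(x)$, and so they are injective on faces. Such a map is \emph{valid} if $\xi(\varphi(S))=\xi(\psi(S))$ for every face $S$ in its domain. If $\varphi$ is defined on the earlier neighbours of $x$, let $N_\varphi(x)$ be the set of $v\in V(x)$ for which mapping $x$ to $v$ gives the correct colour to all $b(x)$ faces with latest vertex $x$. We say that $x$ \emph{fails} if $|N_\varphi(x)|<\frac12k^{-b(x)}|V(x)|$.

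\step{The random experiment.}
For every $x$, every map $\varphi$ on the earlier neighbours of $x$ and every $j\in[s]$, independently choose $\omega_x(\varphi,j)$ uniformly from $N_\varphi(x)$, or from $V(x)$ if $x$ fails. The tables $\omega_x$ are the coordinates of our product space. Every $\sigma\colon V(H)\to[s]$ defines a map $\varphi_\sigma$, round by round, through $\varphi_\sigma(x)=\omega_x(\varphi,\sigma(x))$, where $\varphi$ is the restriction of $\varphi_\sigma$ to the earlier neighbours of $x$. We call $\omega_x(\varphi,1),\dots,\omega_x(\varphi,s)$ the \emph{options} of $x$ under $\sigma$. The options and $\varphi_\sigma(x)$ depend only on the tables and the values of $\sigma$ on $K(x)$.

We will use the local lemma to find tables that are good for all $\sigma$ at once, and only then choose $\sigma$ so that $\varphi_\sigma$ is injective.

\step{Estimates for a fixed $\sigma$.}
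Reveal $\varphi_\sigma$ one vertex at a time, in the order of the rounds. Given the past, $\varphi_\sigma(x)$ takes each value with probability at most
\begin{equation}\label{eq:spread}
2k^{b(x)}/|V(x)|\le M/n .
\end{equation}

Fix $x$ and $B\subseteq V(x)$, and let $K'=K(x)\setminus\{x\}$. For $j=0,1,2$, Lemma~\ref{lem:counting} applied to $K'$ together with $j$ copies of $x$ gives
\[
\sum_{\varphi\text{ valid on }K'}|N_\varphi(x)\cap B|^j=\big(k^{-b(x)}|B|\big)^j\prod_{y\in K'}k^{-b(y)}|V(y)|\ \pm\ o(n^{|K'|+j}).
\]
By Chebyshev's inequality, all but $o(n^{|K'|})$ valid maps have $|N_\varphi(x)\cap B|=k^{-b(x)}|B|\pm o(n)$. By~\eqref{eq:spread}, $\varphi_\sigma$ extends one of the exceptions with probability $o(1)$. If no vertex of $K'$ fails, then $\varphi_\sigma$ is valid on $K'$. Taking $B=V(x)$ and considering an earliest failure, we see that each cone contains a failing vertex with probability $o(1)$.

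Now let $|B|=\beta|V(x)|$ with $\beta\le1-\gamma'$. Given the past, the options of $x$ are independent. Each lies in $B$ with conditional probability at most $2k^b\beta$ always, and at most $\beta+o(1)$ with probability $1-o(1)$. Using the first bound if $\beta\le(2k^b)^{-2}$ and the second one otherwise, we obtain
\begin{equation}\label{eq:options}
\PP[\text{all options of $x$ under $\sigma$ lie in }B]\le\beta^{s/2}.
\end{equation}

Next let $e$ be an edge with latest vertex $x$, let $K=K(x)$, and let $z=\sum_{y\in K}b(y)$ be the number of faces in $K$. By Lemma~\ref{lem:counting} and (i), at most $(\eta k^{-(2^r-1)}+o(1))n^r$ valid maps on $e$ have their image outside $C$. Apply Lemma~\ref{lem:counting} again, to the $z-(2^r-1-r)$ faces in $K$ that are not contained in $e$, with the indicator of these maps as a factor of $f$. It shows that at most
\[
k^{-z}\eta\,(n/k)^r\prod_{y\in K\setminus e}|V(y)|+o(n^{|K|})
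\]
valid maps on $K$ send $e$ outside $C$. By~\eqref{eq:spread}, each occurs with probability at most $2^\kappa k^z/\prod_{y\in K}|V(y)|$. Together with~\eqref{eq:slices} this gives
\begin{equation}\label{eq:edge}
\PP[\varphi_\sigma(e)\notin C]\le2^\kappa\eta/\gamma'^r+o(1)\le2^{\kappa+1}\eta/\gamma'^r .
\end{equation}

\step{Bad events.}
We apply Lemma~\ref{lem:local}(a) with $\theta=1/2$. Each bad event below concerns some number $u$ of vertices of $H$ and is supported on the union of their cones. We include it once for each choice of $\sigma$ on that union. So in the loads its probability is multiplied by at most $(2s)^{\kappa u}$. There are three kinds, and each contributes at most $1/6$ to the load of any $y\in V(H)$.

\emph{Missing edges.} For each edge $e$, we forbid $\varphi_\sigma(e)\notin C$. This concerns only the latest vertex of $e$. At most $\kappa\Delta$ edges are relevant to $y$, so the bound follows from~\eqref{eq:edge} and~\eqref{eq:constants}.

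\emph{Crowded sets.} For $B\subseteq V_{i,c}$ with $1\le|B|\le|X_{i,c}|$ and $Q\subseteq X_{i,c}$ consisting of $u=\lceil|B|/\kappa^2\rceil$ vertices with pairwise disjoint cones, we forbid that all options of all $x\in Q$ lie in $B$. Let $\beta=|B|/|V_{i,c}|\le1-\gamma'$. By independence and~\eqref{eq:options}, the probability is at most $\beta^{su/2}$. There are at most $\kappa$ choices for the vertex of $Q$ whose cone contains $y$, and it determines $i$ and $c$. For each $u$ there are at most $\kappa^2$ values of $|B|$, and for each of them at most $(e\kappa^2/\beta)^u$ sets $Q$ and $(e/\beta)^{\kappa^2u}$ sets $B$. By~\eqref{eq:constants},
\[
(e\kappa^2/\beta)(e/\beta)^{\kappa^2}(2s)^\kappa\beta^{s/2}\le1/(12\kappa^3),
\]
so the contribution is at most $\kappa^3\sum_{u\ge1}(12\kappa^3)^{-u}\le1/6$.

\emph{Members of $\cG$.} For $T\in\cG$, regarded as an $r$-graph without isolated vertices, and every embedding $f$ of $T$ into $H$, we forbid that $\varphi_\sigma(f(v))=v$ for all $v\in V(T)$. Let $T$ have $u\le r|T|$ vertices and $a$ components. By~\eqref{eq:spread} the probability is at most $(M/n)^u$, and at most $u\kappa\chi^un^{a-1}$ embeddings are relevant to $y$. Each component $J$ embeds into $H$, so $n^{r-v(J)}\le q^{e(J)-1}$. As $qn^{r-1}\ge1$, this gives
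\[
n^{a-1-u}\le n^{-1}q^{|T|}(qn^{r-1})^{-a}\le q^{|T|}/(qn^r).
\]
By the choice of $A$, the contribution is at most $\sum_{T\in\cG}(Aq/6)^{|T|}/(qn^r)\le1/6$.

\step{Choosing $\sigma$.}
Fix tables for which no bad event occurs, and suppose that $\sigma$ has been chosen on the rounds before $c$. This determines the options of all $x\in X_{i,c}$. They satisfy Hall's condition. Otherwise the options of some non-empty $Q'\subseteq X_{i,c}$ would lie in a set $B\subseteq V_{i,c}$ of size $|Q'|$. Since each cone meets at most $\kappa^2$ cones, $Q'$ contains $\lceil|B|/\kappa^2\rceil$ vertices with pairwise disjoint cones, which would give a bad event. So we can extend $\sigma$ to round $c$ in such a way that $\varphi_\sigma$ is injective on each $X_{i,c}$. The slices are disjoint, and hence in the end $\varphi_\sigma$ is an embedding of $H$ into $C$ whose image contains no member of $\cG$.
\end{proof}

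\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{Proof outline}
Lemma~\ref{lem:containers} places each $H$-free $r$-graph in a container $C$ in which the copies of $H$ have a light cover. We regularise $C$ and delete the edges in cells that are not full, as well as the edges at a few vertices of each colour. A copy of $H$ in what remains would contradict Lemma~\ref{lem:embedding}. Thus $C$ is close to an $H$-free $r$-graph, and by the dense theorem it has many vertices of low degree. As there are only $\exp(o(pn^r))$ containers, $\Gamma$ has a vertex of low degree inside each of them.

\subsection{Rigorous details}

\begin{proof}[Proof of Theorem~\ref{thm:containers}]
We may assume that $\gamma<1$ and that $H$ has no isolated vertices. Let $\eta$, $\eps(k)$ and $A(k)$ be given by Lemma~\ref{lem:embedding} on input $r$, $\Delta$ and $\gamma/4$, where we may take $\eps(k)\le1/(2k)$. Let $k_0$ be given by Theorem~\ref{thm:regularity} for $\nu=\gamma\eta/2$. Put $A=\max_{k\le k_0}A(k)$, $c=1/(4k_0)$ and $q=n^{-1/m_r(H)}$.

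Every edge of a subgraph $J\subseteq H$ other than a fixed one has a vertex outside that edge, so $e(J)-1\le\Delta(v(J)-r)$. Hence $n^{1-r}\le q\le n^{-1/\Delta}$. Let $\cF$ be the family of copies of $H$ in the complete $r$-graph on $[n]$. We can apply Lemma~\ref{lem:containers} with $N=\binom nr$, with $Aq$ in place of $q$ and with $t=qn^r$. It gives a family $\cC$ of $\exp(O(qn^r\ln^{25}n))$ containers which satisfies (i), and $c_{Aq}(\cF[C])\le qn^r$ for all $C\in\cC$.

Apply Theorem~\ref{thm:regularity} to $C\in\cC$. A cell in $C^*$ that is not $\eta$-full has more than an $\eta$-proportion of its $r$-sets in $C^*\setminus C$. So at most $|C\triangle C^*|/\eta\le\gamma n^r/2$ edges of $C$ lie in cells that are not $\eta$-full. Delete them. Choose $\lceil\gamma|V_i|/4\rceil$ vertices in each $V_i$ and delete also the at most $\gamma n^r/2$ edges meeting these vertices. Call the result $D$. An embedding of $H$ into $D$ would satisfy the assumptions of Lemma~\ref{lem:embedding}, and so would any homomorphism if $v(H)\le cn$. This would imply $c_{Aq}(\cF[C])>qn^r$, and hence (ii) holds.
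\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:transfer}]
We may assume that $\gamma$ is small. Choose $\gamma'>0$ small in terms of $r$, $\Delta$, $s$ and $\gamma$, and apply Theorem~\ref{thm:containers} with $\gamma'$ to every $H$ satisfying~\eqref{eq:H}. There are $n^{O(n)}$ such $H$, and if there is one then $pn^r\ge n\ln^{26}n$. So we obtain $\exp(o(pn^r))$ triples $(H,C,D)$. For each of them let $\cZ$ consist of $\lceil\gamma n^d\rceil$ $d$-sets of smallest degree in $D$. By Chernoff's inequality and the union bound, a.a.s.\ all triples satisfy
\[
|\Gamma\cap C|\le p|D|+2\gamma'pn^r\qquad\text{and}\qquad
\sum_{Z\in\cZ}\deg_{\Gamma\cap C}(Z)\le p\sum_{Z\in\cZ}\deg_D(Z)+2^r\gamma'pn^r .
\]
Every $H$-free $G\subseteq\Gamma$ lies in some $\Gamma\cap C$, so the first inequality proves (b). In (a), since $D$ is $H$-free, every $Z\in\cZ$ has $\deg_D(Z)<\alpha\binom n{r-d}$. By the second inequality some $Z\in\cZ$ has $\deg_G(Z)<(\alpha+\gamma)p\binom n{r-d}$, which proves (a).

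A.a.s.\ any $s$ containers whose union contains $\Gamma$ miss at most $\gamma'n^r$ of the $r$-sets, as $(1-p)^{\gamma'n^r}\exp(o(pn^r))=o(1)$. If (c) fails for $H$, we thus obtain $D_1,\dots,D_s$, none of which admits a homomorphism from $H$, whose union misses at most $(s+1)\gamma'n^r$ of the $r$-sets. For small $\gamma'$ this union contains a large complete $r$-graph, and by Ramsey's theorem some $D_i$ contains a complete $r$-graph on $r\Delta$ vertices. But $H$ has a homomorphism to the latter, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\gamma'>0$ be small in terms of $\gamma$ and $r$. Suppose that all but at most $\gamma'n$ vertices of an $r$-graph on $[n]$ have degree at least $(\alpha+\gamma/2)\binom n{r-1}$. By the bounded differences inequality, a random set of $h$ such vertices a.a.s.\ induces minimum vertex degree at least $\alpha\binom h{r-1}$, and so it spans a copy of $H$. Now apply Corollary~\ref{cor:transfer}(a) with $d=1$, with $\gamma'$ in place of $\gamma$ and with $\alpha+\gamma/2$ in place of $\alpha$.
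\end{proof}

\section{Hamilton \texorpdfstring{$\ell$}{l}-cycles in random hypergraphs}\label{sec:Hamilton}

Throughout this section $L=\ln n$ and $g=r-\ell$. A light cover can block a few vertices completely, so these have to be treated inside $G$ itself. We therefore set aside a sparse subgraph $S\subseteq G$ that can cover \emph{any} small vertex set by paths, and only then choose the container. In this way the cover will place no restriction on the edges of $S$.

\subsection{A covering lemma}

\begin{lemma}\label{lem:covering}
Let $1\le\ell<r$, $\gamma>0$, $p\ge L^6/n^g$ and $k=\ell\lceil L\rceil$. A.a.s.\ every spanning $G\subseteq\Gamma=\Hrnp$ with $\delta_\ell(G)\ge\gamma pn^g$ has a subgraph $S$ with at most $L^6n^\ell$ edges and the following property. For every set $X$ of at most $n/L^4$ vertices and every set $\cB$ of at most $n^\ell/L$ ordered $\ell$-tuples, $X$ is covered by at most $|X|$ vertex-disjoint $\ell$-paths in $S$, each with $2k$ edges and with both ends outside $\cB$.
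\end{lemma}
\begin{proof}
Let $D=L^6$, and obtain $\Gamma_0\sim H^{(r)}(n,D/n^g)$ by keeping the edges of $\Gamma$ independently with probability $D/(pn^g)$. Let $\Omega$ be the set of ordered $\ell$-tuples of distinct vertices. For $a,b\in\Omega$ let $A_{ab}$ count the ordered edges of $\Gamma_0$ that begin with $a$ and end with $b$. Let $E_{ab}$ be the probability that $a$, followed by $g$ independent uniformly random vertices, ends with $b$. The row and column sums of $E$ are at most $1$, and the entries of $E^\ell$ are at most $n^{-\ell}$. The matrix $DE-\EE A$ is non-negative with row and column sums $O(D/n)$. Finally, let $A'_{aw}=\deg_{\Gamma_0}(a\cup\{w\})$ for a vertex $w\notin a$, and $A'_{aw}=0$ for $w\in a$, so that $\EE A'_{aw}\le D/n$.

Both $A$ and $A'$ are sums of independent non-negative matrices, one for each $r$-set, whose entries add up to $O(1)$. So we can take $v$ in Theorem~\ref{thm:Bernstein} to be of the order of the largest row or column sum of the expectation. Hence a.a.s.
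\begin{equation}\label{eq:spectral}
\|A/D-E\|=O(L^{-5/2})\qquad\text{and}\qquad\|A'-\EE A'\|/D=O(L^{-5/2}n^{(\ell-1)/2}).
\end{equation}
A.a.s.\ we also have $|\Gamma_0|\le Dn^\ell$, and all entries of $A'$ are at most $L$. So a.a.s.\ $\Gamma$ is such that $\Gamma_0$ has these properties with conditional probability at least $1/2$. For such $\Gamma$ and any given $G$, Chernoff's inequality lets us fix such a $\Gamma_0$ for which $S=G\cap\Gamma_0$ satisfies $\delta_\ell(S)\ge\gamma D/2$.

\step{Random walks.}
The \emph{walk with root $v$} starts from a uniformly random tuple of $\Omega$ with first entry $v$. A step chooses a uniformly random edge of $S$ containing the last $\ell$ vertices and appends its other $g$ vertices in random order. We make $k$ steps, and then $k$ steps in the same way in the opposite direction. The walk is \emph{good for $U$} if it repeats no vertex, its ends are not in $\cB$, and no vertex other than the root is in $U$. We claim the following.
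\begin{itemize}
\item[($\star$)] If $\emptyset\ne X'\subseteq X$ and $|U|\le L^2|X'|$, then for some $v\in X'$ the walk with root $v$ is good for $U$ with probability at least $2/3$.
\end{itemize}
Choose $v\in X'$ uniformly, and let the row vector $f_i$ be the distribution of the end after $i$ steps in one direction. Then $\|f_0\|=\Theta\big((|X'|n^{\ell-1})^{-1/2}\big)$, and $f_{i+1}\le\frac2{\gamma D}f_iA$ entrywise. By~\eqref{eq:spectral},
\[
\|f_{i+1}\|=O(\|f_i\|)\qquad\text{and}\qquad\|f_{i+\ell}\|=O\big(n^{-\ell/2}+L^{-5/2}\|f_i\|\big).
\]
Hence $\|f_i\|=O(\|f_0\|)$ for all $i$, and $\|f_k\|=O(n^{-\ell/2})$. By Cauchy--Schwarz, an end lies in $\cB$ with probability $O(L^{-1/2})$. A given step appends a vertex of $U$ with probability at most
\[
\tfrac2{\gamma D}f_iA'\one_U=O\big(|U|/n+L^{-5/2}n^{(\ell-1)/2}\|f_0\|\,|U|^{1/2}\big)=O(L^{-3/2}),
\]
and it appends one of the $O(L)$ earlier vertices with probability $O(L^2/D)$. The starting tuple without its root meets $U$ with probability $O(L^{-2})$. As there are $O(L)$ steps, ($\star$) follows.

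\step{Disjoint paths.}
Using ($\star$) repeatedly with $U=X'$, and choosing the last vertex first, order $X$ as $v_1,\dots,v_h$ so that the walk with root $v_i$ is good for $\{v_1,\dots,v_i\}$ with probability at least $2/3$. Let $\cP_i$ consist of the vertex sets of these good walks, with the root removed; they have size $O(L)$. Two events of probability at least $2/3$ intersect, so ($\star$) also verifies the condition of Theorem~\ref{thm:Haxell}. We obtain paths $P_i$ with roots $v_i$ such that the sets $V(P_i)\setminus\{v_i\}$ are pairwise disjoint. For $i=1,\dots,h$ in turn, keep $P_i$ unless $v_i$ lies on a path kept before. The kept paths cover $X$. They are disjoint, because for kept paths $P_i$ and $P_j$ with $i<j$ we have $v_j\notin P_i$ and $v_i\notin P_j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Hamilton}}
Inside the container we build a cycle from random segments of constant size, as in~\cite{KMP}. The local lemma makes all these segments avoid the cover.

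\begin{proof}[Proof of Theorem~\ref{thm:Hamilton}]\mbox{}

\step{Setup.}
Let $\Gamma=\Hrnp$, $\mu=\mu_d(r,\ell)$, $q=L/n^g$ and $t=n^\ell/L^{6r+1}$. For every $r$-graph $S$ on $[n]$ with at most $L^6n^\ell$ edges and no Hamilton $\ell$-cycle, apply Lemma~\ref{lem:containers} to
\[
\cF_S=\{F\setminus S\colon F\text{ is a Hamilton $\ell$-cycle on }[n]\}.
\]
Altogether we obtain $\exp(O(n^\ell L^{6r+28}))$ containers. Call a $d$-set \emph{poor} in a container $C$ if its degree is less than $(\mu+\gamma/2)\binom n{r-d}$. Suppose that $C$ has more than $n^d/L^{6r}$ poor sets. By Chernoff's inequality, applied to the sum of their degrees in $\Gamma\cap C$, we have $\delta_d(\Gamma\cap C)<(\mu+\gamma)p\binom n{r-d}$ with probability $1-\exp(-\Omega(n^\ell L^{16r}))$. Since $r\ge3$, a.a.s.\ this holds for all such containers.

Fix $\Gamma$ with this property and that of Lemma~\ref{lem:covering}, and suppose that some $G$ as in the theorem has no Hamilton $\ell$-cycle. Since $\ell\le d$, double counting gives $\delta_\ell(G)=\Omega(pn^g)$, so Lemma~\ref{lem:covering} provides $S\subseteq G$. As $G$ is $\cF_S$-free, it lies in a container $C$. This container has at most $n^d/L^{6r}$ poor sets, and $\cF_S[C]$ has a cover $\cG$ with $w_q(\cG)\le t$. We will find a member of $\cF_S[C]$ that is not covered.

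\step{Covering the exceptional vertices.}
For a vertex set $Y$ put
\[
\omega(Y)=\sum_{T\in\cG\colon Y\subseteq V(T)}\big(\sqrt L/n^g\big)^{|T|}.
\]
Since $2^{v(T)}\le L^{|T|/2}$, we have $\sum_Y\omega(Y)\le t$. A set $Y$ with $1\le|Y|\le r$ is \emph{heavy} if it is poor or if $\omega(Y)>n^{\ell-|Y|}/L$. There are at most $2n^j/L^{6r}$ heavy $j$-sets. A set $Y$ with $1\le|Y|\le\ell$ is \emph{bad} if, for some $j\ge|Y|$, it lies in more than $n^{j-|Y|}/L^{3r}$ heavy $j$-sets. There are $O(n^i/L^{3r})$ bad $i$-sets, and every heavy set of size at most $\ell$ is bad.

Let $X$ consist of the bad vertices and one arbitrary vertex, so that $1\le|X|=O(n/L^{3r})$. Let $\cB$ be the set of $\ell$-tuples with a bad subset. Cover $X$ by paths in $S$ as in Lemma~\ref{lem:covering}.

\step{A random arrangement.}
Let $m_0$ be a large constant, $m_1=\ell+2gm_0$ and $\theta=1/m_1$. Take an $\ell$-cycle on $n$ abstract \emph{positions}, and place the covering paths on subpaths of it that are spaced as evenly as possible. We call their vertices and positions \emph{pinned}. The remaining edges of the cycle form vertex-disjoint $\ell$-paths, called \emph{stretches}. Each has at least $L^4$ edges, and only its two ends are pinned. Cut each stretch into \emph{segments}, which are $\ell$-paths with between $m_0$ and $2m_0$ edges such that consecutive ones share an end. Each position lies in at most two segments. Extend the placement to a bijection $\pi$ from positions to vertices, uniformly at random.

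We apply Lemma~\ref{lem:local}(b) to the unpinned positions and vertices, with three kinds of events. An event that prescribes $u$ values of $\pi$ contributes at most $(O(1)/n)^u$ to a load. In the estimates, $y$ is an unpinned position and $w$ is an unpinned vertex. Note that $w$ is not bad.

\emph{Heavy sets.} We forbid that a heavy set occupies given positions which lie in one stretch and are within distance $L^3$ of each other along it. The pinned part $Y$ of such a heavy $j$-set lies in one end of the stretch. So $Y$ is not bad, and $|Y|<j$. There are $O(L^{3r-3})$ tuples of positions containing $y$, and for each of them $O(n^{j-|Y|}/L^{3r})$ heavy sets, which gives $y$ the load $O(L^{-3})$. For $w$ and $Y=\emptyset$ there are $O(nL^{3r-3})$ tuples and at most $n^{j-1}/L^{3r}$ heavy sets. For $Y\ne\emptyset$ there are $O(|X|L^{3r-3})$ tuples, each with at most $n^{j-|Y|-1}$ sets containing $w$. So $w$ also gets the load $O(L^{-3})$.

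\emph{Sparse segments.} For each segment, with set of positions $I$, we forbid every assignment of $I$ in which some $d$-subset of $\pi(I)$ is not poor but has degree less than $(\mu+\gamma/4)\binom{|I|}{r-d}$ in $C[\pi(I)]$. Fix the vertices on $d$ positions and on at most one further position. At least $|I|-2r$ positions remain, and up to total variation distance $o(1)$ their vertices are independent and uniform in $[n]$. By McDiarmid's inequality, a forbidden assignment of $I$ occurs with probability at most $\rho=m_1^de^{-cm_0}+o(1)$, where $c=c(r,\gamma)>0$, even after conditioning on one value of $\pi$. As $(1-\theta)^{-2m_1}\le16$, both $y$ and $w$ get a load of at most $32\rho$, which is at most $\theta/2$ for large $m_0$.

\emph{Members of $\cG$.} A \emph{rearrangement} permutes the positions within each segment and fixes the ends of all segments. A \emph{placement} of $T\in\cG$ is an injection $f$ from $V(T)$ to the positions which, followed by some rearrangement, maps all edges of $T$ to edges of stretches. For each placement consistent with the pinned vertices, we forbid that $\pi(f(v))=v$ for all $v\in V(T)$. We omit those events that imply an event of the first kind.

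Each component $J$ of $T$ is placed within one stretch, and as a subgraph of an $\ell$-path it satisfies $v(J)\ge\ell+g|J|$. Once one of its vertices is placed, there are $O(1)^{|J|}$ ways to place the others. If $J$ has $j\le2\ell$ pinned vertices, then it prescribes at least $g|J|+\ell-j$ values of $\pi$. So, summed over its placements, $J$ contributes a factor of at most $(O(1)/n^g)^{|J|}\rho_J$ to a load, where we may take $\rho_J$ as follows.
\begin{itemize}
\item If $|J|>L^2$, then $\rho_J=n^{-\ell}$, because $n^{2\ell+1}\le2^{|J|}$.
\item If $|J|\le L^2$ and $J$ has no pinned vertex, then $\rho_J=n^{1-\ell}$, and even $\rho_J=n^{-\ell}$ if $J$ has to use the position $y$.
\item If $|J|\le L^2$ and the pinned vertices of $J$ form a set $Y\ne\emptyset$, then $Y$ lies in one end of the stretch and $\rho_J=n^{|Y|-\ell}$.
\end{itemize}
In all cases $\rho_J\le1$, and we keep this factor only for the component that uses $y$ or $w$. The constants are absorbed by $L^{|T|/2}$. Hence $y$ gets a load of at most
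\[
n^{-\ell}\omega(\emptyset)+\sum_Yn^{|Y|-\ell}\omega(Y)=O(1/L),
\]
where $Y$ runs through the non-empty subsets of the two ends of the stretch of $y$. In the third case $J$ is placed on positions within distance $m_1L^2\le L^3$, so if $w\in V(J)$ then $Y\cup\{w\}$ is not heavy. Hence $w$ gets a load of at most
\[
n^{1-\ell}\omega(\{w\})+\sum_Yn^{|Y|-\ell}\omega(Y\cup\{w\})\le\frac1L+\frac{O(|X|)}{nL},
\]
where now $Y$ runs through the non-empty subsets of ends of stretches for which $Y\cup\{w\}$ is not heavy.

\step{Obtaining the cycle.}
All loads are at most $\theta/2+o(1)$, so we can fix $\pi$ for which no forbidden event occurs. No segment contains a poor set, and therefore each $C[\pi(I)]$ has minimum $d$-degree at least $(\mu+\gamma/4)\binom{|I|}{r-d}$. By the definition of $\mu$, it has a spanning $\ell$-path with the ends given by $\pi$. These paths and the covering paths together form a Hamilton $\ell$-cycle $F\subseteq C$. So $F\setminus S$ contains some $T\in\cG$. The covering paths lie in $S$, so all edges of $T$ come from segments, and $\pi^{-1}$ restricts to a placement of $T$. This is a forbidden event of the third kind or implies one of the first kind, a contradiction.
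\end{proof}

\end{document}
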